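# Distributed Shortest Paths: The Polynomial Price of Accuracy

Claude

*Autonomous unpublished manuscript*

## Abstract

We study single-source shortest paths (SSSP) in the CONGEST model, on networks with $n$ nodes and hop diameter $D$. Nanongkai (STOC 2014) gave a $(1+o(1))$-approximation in $\tilde O(n^{1/2}D^{1/4}+D)$ rounds, and later work reached the optimal $\tilde O(\sqrt n+D)$. It has remained open whether this time suffices for exact distances, or even for directed reachability.

Our main result is that it does not. For every constant $\lambda\in[1/2,2/3)$ there is $\delta>0$ such that both problems need $\Omega(n^{\lambda+\delta})$ rounds on networks of diameter $\Theta(n^\lambda)$. The threshold $2/3$ is best possible. We also give a $(1+\epsilon)$-approximation algorithm that takes $\tilde O((\sqrt n+D)/\epsilon)$ rounds, and prove that a polynomial dependence on $1/\epsilon$ is necessary.

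The lower bounds come from a new tradeoff for two-party reachability on $N$ vertices: protocols with $N^{2-\eta}$ bits need $N^{\Omega_\eta(1)}$ rounds. As a by-product, semi-streaming reachability needs polynomially many passes. The previous bound was $\Omega(\log N/\log\log N)$.

## 1 Introduction

Many global problems in distributed computing have time complexity $\tilde\Theta(\sqrt n+D)$. The term $D$ pays for the distance that information travels, and the term $\sqrt n$ pays for congestion. Minimum spanning tree is the classic example. Approximate SSSP joined the list through a line of work that includes [Nan14, HKN16, BFKL21].

Exact SSSP has resisted. Its best algorithms match $\sqrt n+D$, up to $n^{o(1)}$ factors, only when $D\le n^{1/4}$ or $D\ge n^{2/3}$, and no lower bound has explained the gap in between. Nanongkai [Nan14, Problem 7.4] already asked whether $s$-$t$ reachability can be decided in $\tilde O(\sqrt n+D)$ time. We answer this question negatively, and show that accuracy in distance computation has a polynomial price.

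### 1.1 The Model

The network is a connected undirected graph $G$ with $n$ nodes and unweighted diameter $D$. Nodes have $O(\log n)$-bit IDs and unlimited computing power. Initially a node knows $n$, its neighbors, and the weights or directions of its incident links. In each synchronous round it may send $O(\log n)$ bits over each link. Weights are integers in $[1,\mathrm{poly}(n)]$. Weights and directions do not affect communication.

The notations $\tilde O$ and $\tilde\Omega$ hide polylogarithmic factors, and "w.h.p." means with probability $1-1/\mathrm{poly}(n)$. All our lower bounds hold for algorithms with shared randomness and error probability $1/3$.

### 1.2 Problems & Definitions

In *SSSP*, every node $v$ must learn its weighted distance $\mathrm{dist}(s,v)$ from a source $s$. In the *$(1+\epsilon)$-approximate* version it must learn a value between $\mathrm{dist}(s,v)$ and $(1+\epsilon)\mathrm{dist}(s,v)$. In *$s$-$t$ reachability*, links are directed, and $t$ must learn whether there is a directed path from $s$ to $t$.

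A *split layered graph* of even length $L$ is a directed graph with layers $0,\dots,L$, in which every edge goes from one layer to the next. It has a vertex $s$ in layer $0$ and a vertex $t$ in layer $L$. The vertices are public. Alice knows the edges that leave even layers, and Bob knows those that leave odd layers. They must decide whether $s$ reaches $t$. A *round* of their protocol is one message.

### 1.3 Our Results

| Problem | Reference | Time |
|---|---|---|
| $(1+o(1))$-approx. SSSP | [Nan14] | $\tilde O(n^{1/2}D^{1/4}+D)$ |
| $(1+\epsilon)$-approx. SSSP | [BFKL21, RGHZL22] | $\tilde O((\sqrt n+D)/\epsilon^{O(1)})$ |
| | **this paper** | $\tilde O((\sqrt n+D)/\epsilon)$ |
| | **this paper** | $\tilde\Omega(\sqrt n/\epsilon^{c})$ for $D=\Theta(\sqrt n)$ |
| Exact SSSP, reachability | [CF23, RHMGZ23] | $\tilde O(\sqrt n+D+n^{2/5+o(1)}D^{2/5})$ |
| | [DHK+12] | $\tilde\Omega(\sqrt n+D)$ |
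| | **this paper** | $D\cdot n^{\Omega(1)}$ for $D=\Theta(n^\lambda)$, $\frac12\le\lambda<\frac23$ |

*Table 1: Previous and new bounds.*

Our main result separates exact from approximate distances.

**Theorem 1.1 (Exact SSSP and reachability).** *For every constant $\lambda\in[1/2,2/3)$ there is $\delta>0$ such that $s$-$t$ reachability and exact undirected SSSP both require $\Omega(n^{\lambda+\delta})$ rounds on $n$-node networks of diameter $\Theta(n^\lambda)$.*

The range cannot be extended to $\lambda\ge2/3$, where the upper bound in Table 1 is $D\cdot n^{o(1)}$.

The next theorem strengthens the main theorem of [Nan14] and limits how much further it can be strengthened.

**Theorem 1.2 (The price of accuracy).**

*(a) For $1/n\le\epsilon\le1$, undirected SSSP can be $(1+\epsilon)$-approximated w.h.p. in $\tilde O((\sqrt n+D)/\epsilon)$ rounds.*

*(b) There is a constant $c>0$ such that, for $n^{-c}\le\epsilon\le1$, this problem requires $\tilde\Omega(\sqrt n/\epsilon^{c})$ rounds on networks of diameter $\Theta(\sqrt n)$.*

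To our knowledge, all earlier bounds of the form $\tilde O((\sqrt n+D)/\epsilon^{O(1)})$ are superlinear in $1/\epsilon$. The lower bounds rest on the following tradeoff.

**Theorem 1.3 (Rounds versus communication).** *For every $\eta>0$ there is $\delta>0$ such that every protocol with at most $N^\delta$ rounds for reachability in $N$-vertex split layered graphs communicates $\Omega(N^{2-\eta})$ bits.*

In comparison, $O(N^2)$ bits suffice with one message, and $\tilde O(N)$ bits suffice with unlimited rounds.

**Corollary 1.4 (Streaming).** *For every $\eta>0$, a streaming algorithm with $O(N^{2-\eta})$ space needs $N^{\Omega_\eta(1)}$ passes to decide directed $s$-$t$ reachability, or to compute an $s$-$t$ distance exactly in an unweighted undirected graph.*

The exponents $\delta$ and $c$ that we obtain are very small, and we have not optimized them.

### 1.4 Related Work

**Approximate distances.** Henzinger, Krinninger and Nanongkai [HKN16] improved the time of [Nan14] to $n^{1/2+o(1)}+D^{1+o(1)}$. The $n^{o(1)}$ factors were removed in [BFKL21]; see also [RGHZL22]. Our algorithm combines the overlay network of [Nan14] with the streaming algorithm of Assadi, Hoppenworth and Sundaresan [AHS25], which starts from a spanner and repeatedly reweights and samples violated edges. Our change is to sample incrementally, which saves a factor $1/\epsilon$ in communication per iteration.

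**Exact distances and reachability.** Sublinear exact algorithms began with Elkin [Elk17]. The best bound is due to Cao and Fineman [CF23] and to Rozhoň et al. [RHMGZ23]. For reachability see also [JLS19]. The lower bound $\tilde\Omega(\sqrt n+D)$ comes from [PR00, DHK+12]. Our networks are variants of theirs. Round-limited communication was used for CONGEST lower bounds in [NDP11].

**Streaming.** Guruswami and Onak [GO16] showed that reachability in $\tilde O(N)$ space needs $\Omega(\log N/\log\log N)$ passes. This is still the best lower bound reported in [HLMT26], which gives an algorithm with $N^{1/3+o(1)}$ passes.

The work closest to ours is that of Assadi and Raz [AR20] and Chen et al. [CKP+21], who proved $N^{2-o(1)}$ space bounds for two passes and for $o(\sqrt{\log N})$ passes, respectively. From them we take the idea of superimposing many instances and selecting one by hidden structures placed on both sides of it. Keeping paths apart by strict convexity goes back to Behrend's construction, and was used for directed graphs by Hesse [Hes03]. What is new here is a superposition that can be nested $\Theta(\log N)$ times, with each level multiplying the number of rounds by a constant.

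## 2 Overview

### 2.1 Tool 1: Guarded Formulas (Details in Section 3.1)

A guarded formula consists of $K$ *guards* and $K^2$ *lanes*, each a smaller guarded formula. Every guard controls $K$ lanes, and at most one guard is on. The formula is on if a lane controlled by that guard is on.

An algorithm that queries the leaves has two options at each level. It can find the right guard before inspecting lanes, which doubles its rounds. Or it can inspect all lanes at once, which multiplies its queries by $K$. We show that mixing the options does not help much. At depth $\ell$, nearly $K^{2\ell}$ queries are needed unless the number of rounds is exponential in $\ell$.

### 2.2 Tool 2: Robust Gates (Details in Section 3.2)

We encode such a formula in a layered graph with only slightly more than $K^\ell$ vertices. Thus $K^2$ lanes must fit in the space of about $K$.

A vertex has a position in $\mathbb Z^d$ and a height, and moving with velocity $v$ raises the height by at least $\|v\|_2^2$. Lanes of different guards travel through the same region with different velocities. A path can therefore borrow edges from the wrong lane, but it pays in height when it does.

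Forbidding all borrowing would cost a factor at each level that grows with the length of the lanes, and the graph would be too large. We instead build *gates* that stay correct when a path borrows a constant fraction of its edges. Long *wires* between the sub-gates force the path back to an exact position and height. This restores the guarantee at each level, at the cost of a constant factor.

### 2.3 Sketches of the Proofs

A lifting theorem turns the query bound into a communication bound, and the gates turn that into Theorem 1.3. We then stretch each vertex into a long path, so that every useful exchange between Alice and Bob takes $\Omega(D)$ rounds. This gives Theorems 1.1 and 1.2(b). The algorithm in Section 4 is independent of the two tools.

## 3 Main Tools

Fix an integer $d\ge8$, and set
$$r=(360d)^{d+2},\qquad J=\{0,\dots,r-1\}^d,\qquad K=|J|=r^d .$$
In Sections 3 and 5, hidden constants may depend on $d$.

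### 3.1 Guarded Formulas Need Many Rounds

**Definition 3.1 (Instances).** A level-$0$ instance is a single bit, called a *leaf*. It is *valid*, and it is *on* if the bit is $1$.

A level-$(i+1)$ instance consists of $K+K^2$ level-$i$ instances: a *guard* $j$ for each $j\in J$ and a *lane* $(j,k)$ for each $j,k\in J$. It is *on* if guard $j$ and lane $(j,k)$ are both on for some $j,k$. It is *valid* if all these children are valid and at most one guard is on.

We define a distribution $\mu_i$ on level-$i$ instances with one distinguished leaf, the *key*. Under $\mu_0$ the bit is $0$ and is the key. To sample from $\mu_{i+1}$:

1. Draw all children independently from $\mu_i$. Call the resulting instance $z^0$.
2. Draw $j,k\in J$ uniformly and independently.
3. Let $\gamma$ be the key of guard $j$. Obtain $z$ from $z^0$ by setting $\gamma$ to $1$.
4. Output $z$. Its key is the key of lane $(j,k)$.

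By induction, $z$ is valid and off, and setting its key to $1$ makes it valid and on.

A *query algorithm* works in rounds. In each round it reads a set of leaves that may depend on earlier answers. Put
$$\beta=1+\frac1{2d},\qquad \kappa=2-\frac1\beta,\qquad \rho=\frac{\ln\beta}{\ln K}<\frac1{10}.$$
Then $K^\rho=\beta$. Also $\ln\kappa\ge1-1/\kappa=1/(2d+2)\ge(1-1/d)\ln\beta$, so
$$\kappa^{1/\rho}\ge K^{1-1/d}=r^{d-1}.\tag{1}$$
For a nonnegative vector $q$, let $\|q\|_\rho=(\sum_\tau q_\tau^\rho)^{1/\rho}$. Since $\rho<1$, this function is concave.

**Theorem 3.2 (Finding the key).** *Let $\theta=8/(K\kappa^{1/\rho})$. Run a randomized query algorithm $A$ on $z\sim\mu_i$, and let $q_\tau$ be its expected number of queries in round $\tau$. Then*
$$\Pr[A\text{ queries the key}]\le\theta^i\,\|q\|_\rho .$$

*Proof.* For $i=0$ the probability is at most $\sum_\tau q_\tau\le\|q\|_\rho$. Assume the claim for $i$ and consider level $i+1$. By concavity we may assume that $A$ is deterministic.

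Let $S=\sum_\tau q_\tau^\rho$, which we may assume is positive. Let $m\ge0$ be the largest integer with $\sum_{\tau\le m}q_\tau^\rho\le S/\kappa$. Then $\sum_{\tau\le m+1}q_\tau^\rho>S/\kappa$, and so
$$\frac1\beta\sum_{\tau\le m+1}q_\tau^\rho+\sum_{\tau>m+1}q_\tau^\rho\ \le\ S-\Big(1-\frac1\beta\Big)\frac S\kappa\ =\ \frac S\kappa.\tag{2}$$
Write $p=(2\theta^i/K)(S/\kappa)^{1/\rho}$. We will bound the probability by $4p=\theta^{i+1}\|q\|_\rho$.

**The guard is rarely found early.** Run $A$ on $z^0$. Let $\pi_\tau$ be the conditional probability that $\gamma$ has been queried in rounds $1,\dots,\tau$, given the queries and answers of those rounds. It is a fixed function of this history. Let $A^0$ be the run on $z^0$, stopped after the first round with $\pi_\tau>1/2$.

Suppose $A^0$ performs round $\tau$ after some history. With conditional probability at least $1/2$, the leaf $\gamma$ has not yet been queried. In that case the run on $z$ has the same history and makes the same queries in round $\tau$. Hence $A^0$ makes at most $2q_\tau$ queries in round $\tau$ in expectation.

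The run of $A^0$ is independent of $j$ and $k$. Its expected number of queries in round $\tau$ is therefore at most $2q_\tau/K$ inside guard $j$, and at most $2q_\tau/K^2$ inside lane $(j,k)$.

View the first $m$ rounds of $A^0$ as a randomized algorithm whose input is guard $j$, and which samples $j$ and the other children itself. By induction, it queries $\gamma$ with probability at most $p$. Given that the stopping rule fires by round $m$, the leaf $\gamma$ has been queried with probability more than $1/2$. So the rule fires by round $m$ with probability at most $2p$.

Let $B$ be the event that, by the end of round $m$, $A^0$ has queried $\gamma$ or the rule has fired. Then $\Pr[B]\le3p$.

**Otherwise the key is rarely found.** Let $A^1$ be the run of $A$ on $z$, aborted after any round $\tau\le m$ in which $\gamma$ is queried or $\pi_\tau>1/2$. Until $\gamma$ is queried, the histories on $z$ and $z^0$ coincide. Hence, outside $B$, the run $A^1$ is the full run of $A$ on $z$.

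View $A^1$ as a randomized algorithm whose input is lane $(j,k)$. It samples $j$, $k$ and the other children itself, so it knows $\gamma$. Let $q'_\tau$ be its expected number of queries to this lane in round $\tau$.

* If $\tau\le m+1$ and $A^1$ performs round $\tau$, then $A^0$ performs it with the same queries. So $q'_\tau\le2q_\tau/K^2$.
* If $\tau>m+1$, we use that $z$ is independent of $k$. So $q'_\tau\le q_\tau/K$.

Since $K^\rho=\beta$, inequality (2) gives $\|q'\|_\rho\le(2/K)(S/\kappa)^{1/\rho}$. By induction, $A^1$ queries the key with probability at most $p$. Adding $\Pr[B]$ completes the proof. ∎

### 3.2 Robust Gates

Suppose that for each leaf $e$, Alice holds a string $A_e\in\{0,1\}^b$ and Bob holds a string $B_e\in\{0,1\}^b$. The bit at $e$ is their inner product modulo $2$. We now express the value of a valid instance as reachability.

#### 3.2.1 Steps, Frames and Passages

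A *point* is a tuple $(t,y,h,\sigma)$ consisting of a *time* $t\in\mathbb Z$, a *position* $y\in\mathbb Z^d$, a *height* $h\in\mathbb Z$ and a *label* $\sigma\in\{0,\dots,K^2\}$. A *step* with *velocity* $v$ is a pair of points
$$(t,y,h,\sigma)\to(t+1,y+v,h',\sigma')\qquad\text{with}\qquad h'\ge h+\|v\|_2^2 .$$
We write $|\cdot|$ for the maximum norm.

For $u\in\mathbb Z^d$, the *frame* $\Phi[t_0,y_0,h_0,u]$ is the following bijection on points:
$$(t,y,h,\sigma)\mapsto\big(t_0+t,\ \ y_0+y+tu,\ \ h_0+h+2\langle u,y\rangle+t\|u\|_2^2,\ \ \sigma\big).$$
Because $\|v+u\|_2^2=\|v\|_2^2+2\langle u,v\rangle+\|u\|_2^2$, it maps the steps of velocity $v$ exactly onto the steps of velocity $v+u$.

The coordinates of a point *in the frame* are those of its preimage. A point with time $t_0+t$, position $Y$ and height $Z$ has frame position $Y-y_0-tu$ and frame height
$$Z-2\langle u,Y\rangle+t\|u\|_2^2-\big(h_0-2\langle u,y_0\rangle\big).\tag{3}$$
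Height never decreases along a step, in any frame.

Let $g=24dr$. The parameters of level $i$ are
$$V_i=g^i,\qquad L_i=2b\cdot15^i,\qquad X_i=V_iL_i,\qquad H_0=0,\qquad H_i=V_i^2L_i/16\quad(i\ge1).$$
The construction will declare some times of level $i$ to be *locked*. This set of times depends only on $i$. We drop the subscript $i$ when it is clear.

**Definition 3.3 (Gate).** A level-$i$ *gate* $\Gamma$ is a set of steps, called its *edges*, such that:

* every edge has $|v|<V$;
* every endpoint has time in $[0,L]$, position $|y|\le X$ and height in $[0,H]$;
* every edge that starts at a locked time keeps its label.

The *entry* of $\Gamma$ is $(0,0,0,0)$ and its *exit* is $(L,0,H,0)$.

**Definition 3.4 (Passage).** A step is *fast* if $|v|\ge V$. A step is *admissible* for $\Gamma$ if it keeps its label whenever it starts at a locked time, and at least one of the following holds:

* it is an edge of $\Gamma$;
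* it is fast;
* both of its endpoints have $|y|>2X$.

A *passage* of $\Gamma$ is a path of admissible steps from time $0$ to time $L$ that has all its heights in $[0,H]$ and has $|y|\le X$ at some time.

The admissible steps outside $\Gamma$ stand for the edges of other gates that share its vertices.

**Lemma 3.5.** *A passage has at most $H/V^2\le L/16$ fast steps, and all its other steps are edges of $\Gamma$.*

*Proof.* The sum of $\|v\|_2^2$ over the passage is at most $H$. So there are at most $H/V^2$ fast steps, and the sum of $|v|$ over them is at most $H/V\le X$.

Follow the passage forward, or backward, from a time at which $|y|\le X$. Suppose every step so far is fast or an edge. Edges have both endpoints in $|y|\le X$, so the current point is separated from a point with $|y|\le X$ by fast steps only. It therefore has $|y|\le2X$, and the next step is again fast or an edge. ∎

**Theorem 3.6 (Robust gates).** *For all strings $(A_e,B_e)$ describing a level-$i$ instance $z$, there is a level-$i$ gate $\Gamma$ with the following properties.*

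1. *Edges starting at even times depend only on Alice's strings, and edges starting at odd times depend only on Bob's.*
2. *If $z$ is on, then $\Gamma$ contains a path from its entry to its exit.*
3. *If $z$ is valid and $\Gamma$ has a passage, then $z$ is on.*

An entry-to-exit path in $\Gamma$ is a passage. So for valid $z$, such a path exists if and only if $z$ is on. The rest of this section proves Theorem 3.6 by induction on $i$.

#### 3.2.2 The Construction

**Level 0.** All positions and heights are $0$, and no time is locked. The labels encode the states of the usual branching program for inner product. For $m=1,\dots,b$, Alice's edges take a partial sum $p$ to the state $(p,A_e[m])$. Bob's edges then take $(p,a)$ to $p+aB_e[m]\bmod2$.

At time $0$ we keep only the state $p=0$, and at time $2b$ only the state $p=1$. Both get label $0$. Since $H_0=0$, Lemma 3.5 shows that a passage uses only edges. All three properties follow.

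**Level $i+1$.** Write $L,X,V,H$ for the parameters of level $i$ and $L',X',V',H'$ for those of level $i+1$. Let
$$a_k=4Xk,\qquad u_j=2Vj\qquad(j,k\in J),\qquad\qquad h_m=mH'/4\qquad(m=1,2,3).$$
The new gate $\Gamma'$ contains images of the children's gates, which we call *sub-gates*. They occupy three *sub-gate stages*, each of duration $L$.

| Sub-gate | Gate used | Frame |
|---|---|---|
| front guard $j$ | guard $j$ | $\Phi[3L,\ a_j,\ h_1,\ 0]$ |
| lane $(j,k)$ | lane $(j,k)$ | $\Phi[7L,\ a_k,\ h_2+2\langle u_j,a_k\rangle,\ u_j]$ |
| back guard $j$ | guard $j$ again | $\Phi[11L,\ a_j,\ h_3,\ 0]$ |

By (3), two sub-gates of one stage with the same frame velocity assign the same frame height to every point.

The remaining time is divided into four *wire stages*. They have duration $3L$ and start at times $0,4L,8L,12L$. They contain, respectively, a wire

1. from the entry of $\Gamma'$ to the entry of each front guard;
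2. from the exit of front guard $j$ to the entry of lane $(j,k)$, for all $j,k$;
3. from the exit of lane $(j,k)$ to the entry of back guard $j$, for all $j,k$;
4. from the exit of each back guard to the exit of $\Gamma'$.

A *wire* is a path of $3L$ steps. It keeps its position and height during its first $L$ steps and during its last $L$ steps, and moves during the middle $L$. All its interior points carry one label from $\{1,\dots,K^2\}$. Different wires of one stage have different labels.

In a wire stage, we lock the starting times of all steps but the first and the last. In a sub-gate stage, the locked times are inherited from level $i$.

**The wires exist and $\Gamma'$ is a gate.** Let $U=dr^2V^2L$. The origin of each sub-gate's frame has all its coordinates in $[0,6(r-1)X]$ throughout the stage. Hence
$$\text{a point with frame position }|y|\le2X\text{ has position }|Y|\le6rX\le X'.\tag{4}$$
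A wire can thus cover its displacement in $L$ steps with $|v|\le6rV<V'$. This requires a height gain of at most $36U$.

By (3) and (4), every point of a sub-gate in the $m$-th sub-gate stage has height within $H+24U+4U\le30U$ of $h_m$. Moreover $H'/4=135dU\ge96U$. So each wire has to gain at least $36U$ in height, which is enough; we add any surplus to one of its middle steps.

All heights lie in $[0,H']$, and sub-gate edges have $|v|<2rV<V'$. So $\Gamma'$ is a gate.

Property 1 holds because the wires are fixed and all stages start at even times. For Property 2, suppose guard $j$ and lane $(j,k)$ are on. Then follow the wires through front guard $j$, lane $(j,k)$ and back guard $j$.

#### 3.2.3 Soundness (Proof of Property 3)

**Claim 3.7 (Sub-gates do not interfere).** *A step of a sub-gate stage that is admissible for $\Gamma'$ is admissible for every sub-gate $S$ of that stage, in the frame of $S$.*

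*Proof.* The condition on labels is inherited. Suppose that, in the frame of $S$, the step has $|v|<V$ and an endpoint with $|y|\le2X$. We must show that it is an edge of $S$.

In the coordinates of $\Gamma'$ the step is not fast, and by (4) it has an endpoint with $|Y|\le X'$. So it is an edge of $\Gamma'$, and hence of some sub-gate $S^*$ of this stage.

The frame velocities of $S$ and $S^*$ differ by less than $2V$, so they are equal. Their origins are then within $3X$ of each other, so they are equal too. Thus $S^*=S$. ∎

Let $z$ be valid, and let $P$ be a passage of $\Gamma'$. From here on, "fast" means $|v|\ge V'$. By Lemma 3.5, $P$ has at most $15L/16<L$ fast steps, and its other steps are edges of $\Gamma'$.

Consequently, in each wire stage, $P$ uses a wire edge among the first $L$ steps and another among the last $L$ steps. Its label is constant at the interior times of the stage. So all wire edges that $P$ uses in the stage belong to a single wire, which we call *the wire of $P$*.

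**Claim 3.8 (Wires realign the path).** *If a wire of $P$ ends at the entry of a sub-gate $S$, then at that time $P$ satisfies $h\ge V|y|$ in the frame of $S$. If a wire of $P$ starts at the exit of $S$, then at that time $P$ satisfies $h\le H-V|y|$ in the frame of $S$.*

*Proof.* Let $u$ be the frame velocity of $S$. A fast step with velocity $v$ and height gain $\Delta$ satisfies
$$\Delta-2\langle u,v\rangle\ \ge\ |v|^2-4drV|v|\ \ge\ V|v|.\tag{5}$$

For the first statement, take the last wire edge that $P$ uses in the stage. It is among the last $L$ steps, so it ends at the position and height of the entry of $S$. The remaining steps of the stage are fast. Summing over them and using (3), $P$ finishes the stage with $y=\sum v$ and $h=\sum(\Delta-2\langle u,v\rangle)$. Now apply (5).

For the second statement, take the first wire edge that $P$ uses in the stage. It starts at the position and height of the exit of $S$, and the preceding steps of the stage are fast. Summing over them, $P$ begins the stage with $y=-\sum v$ and $h=H-\sum(\Delta-2\langle u,v\rangle)$. Apply (5) again. ∎

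**Claim 3.9.** *Fix a sub-gate stage. Suppose the preceding wire of $P$ ends at $S$ and the following wire of $P$ starts at $S^*$. If $S$ and $S^*$ have the same frame velocity, then both of their instances are on.*

*Proof.* The two frames assign the same heights. Let $y$ be the position of $P$ at the start of the stage, in the frame of $S$. Let $y^*$ be its position at the end, in the frame of $S^*$. By Claim 3.8 and the monotonicity of height,
$$V|y|\ \le\ h_{\rm start}\ \le\ h_{\rm end}\ \le\ H-V|y^*| .$$
So all frame heights of $P$ in this stage lie in $[0,H]$, and $|y|,|y^*|\le H/V\le X$. By Claim 3.7, this part of $P$ is a passage of both $S$ and $S^*$. Their instances are valid, so both are on by induction. ∎

Let the second wire of $P$ go from front guard $j$ to lane $(j,k)$. Let the third go from lane $(j^*,k^*)$ to back guard $j^*$.

All guards have frame velocity $0$. So Claim 3.9, applied to the two guard stages, shows that guards $j$ and $j^*$ are on. Since $z$ is valid, $j=j^*$.

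The lanes $(j,k)$ and $(j^*,k^*)$ therefore have the same frame velocity, and Claim 3.9 shows that lane $(j,k)$ is on. Hence $z$ is on. This proves Theorem 3.6. ∎

## 4 An Algorithm on General Networks

This section proves Theorem 1.2(a). We may assume that $1/\epsilon$ is an integer. We use the standard fact that $m$ messages can be broadcast to all nodes in $O(m+D)$ rounds.

### 4.1 Reduction to an Overlay Network

Let $\mathrm{dist}^h(a,v)$ be the least weight of an $a$-$v$ path with at most $h$ edges.

**Fact 4.1 ([Nan14, Section 3.1]).** *Given $k$ sources, in $\tilde O(k+h/\epsilon+D)$ rounds w.h.p., every node $v$ learns for every source $a$ a value $\omega(a,v)$ with*
$$\mathrm{dist}(a,v)\le\omega(a,v)\le(1+\epsilon)\,\mathrm{dist}^h(a,v).$$
*These values are symmetric between sources.*

The statement in [Nan14] fixes $\epsilon=1/\log n$, but its proof works for every $\epsilon$. For each of $O(\log n)$ scales $2^i$, it rounds weights up to multiples of $\epsilon2^i/(2h)$ and searches to depth $O(h/\epsilon)$ from every source, with random start times.

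Following [Nan14, Section 4.1], take as sources $s$ and a sample that contains each node with probability $n^{-1/2}$. Let $h=\Theta(\sqrt n\log n)$. W.h.p. there are $k=O(\sqrt n)$ sources. Let $G'$ be the graph on the sources whose edge weights are the finite values of $\omega$.

Fix a shortest $s$-$v$ path for each $v$. W.h.p., every $h$ consecutive nodes on each of these paths include a source. Then $G'$ is connected, and
$$\mathrm{dist}(s,v)\ \le\ \min_a\big(\mathrm{dist}_{G'}(s,a)+\omega(a,v)\big)\ \le\ (1+\epsilon)\,\mathrm{dist}(s,v).\tag{6}$$

### 4.2 Computing SSSP on the Overlay Network

**Fact 4.2 ([BS07]; see [BFKL21] for the broadcast version).** *W.h.p., a subgraph of $G'$ that preserves distances up to a factor $\alpha=O(\log n)$ can be computed and made known to all nodes in polylogarithmically many phases. In each phase, every node of $G'$ broadcasts $O(\log n)$ bits.*

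Initialize $F$ to this subgraph, and set $p_e=1/k$ for every edge $e$ of $G'$. Repeat the following $I=\lceil\alpha(\lceil\log_2k\rceil+1)/\epsilon\rceil$ times.

1. Every node computes $\varphi=\mathrm{dist}_F(s,\cdot)$ locally. An edge $e=aa'$ is *violated* if $|\varphi(a)-\varphi(a')|>\omega(e)$.
2. Each violated edge $e$ is broadcast by one of its endpoints with probability $p_e$. Then $p_e$ is replaced by $\min(1,2p_e)$.
3. The broadcast edges are added to $F$.

**Lemma 4.3.** *In the last iteration, $\varphi(a)\le(1+\epsilon)\,\mathrm{dist}_{G'}(s,a)$ for every source $a$.*

*Proof.* An edge of $F$ is never violated, so each edge is violated at most $\lceil\log_2k\rceil+1$ times.

Fix a shortest $s$-$a$ path in $G'$. Across any edge $e$, the function $\varphi$ changes by at most $\alpha\,\omega(e)$. So the error $\varphi(a)-\mathrm{dist}_{G'}(s,a)$ is at most $\alpha$ times the weight of the violated edges on this path.

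The errors of all iterations therefore sum to at most $\alpha(\lceil\log_2k\rceil+1)\,\mathrm{dist}_{G'}(s,a)$. They never increase, so the last one is at most a $1/I$ fraction of this sum. ∎

**Lemma 4.4.** *W.h.p., every iteration broadcasts $O(k\log n)$ edges.*

*Proof.* The vector $\varphi$ is determined by a spanning tree of $G'$, so it has at most $k^k$ possible values. Fix one of them, and consider in order all coin tosses ever made for edges that it violates.

Since $(1-p)e^p\le1$, the probability that these tosses accumulate total success probability $m$ without a success is at most $e^{-m}$. Take $m=\Theta(k\log n)$. By a union bound, w.h.p. this happens for no value of $\varphi$.

Now consider an iteration and its vector $\varphi$. No violated edge is in $F$, so all earlier tosses for these edges failed. Their probabilities thus sum to less than $m$. The current $p_e$ is either $1/k$ or at most twice the probability of the last toss for $e$. Hence the current probabilities of the violated edges sum to at most $k+2m$. A Chernoff bound finishes the proof. ∎

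### 4.3 Putting Everything Together (Proof of Theorem 1.2(a))

Every node $v$ outputs $\min_a(\varphi(a)+\omega(a,v))$. By (6) and Lemma 4.3, this is a $(1+\epsilon)^2$-approximation, and we rescale $\epsilon$ by a constant.

Building $G'$ takes $\tilde O(\sqrt n/\epsilon+D)$ rounds, and initializing $F$ takes $\tilde O(\sqrt n+D)$. By Lemma 4.4, each of the $\tilde O(1/\epsilon)$ iterations takes $\tilde O(\sqrt n+D)$ rounds. ∎

## 5 Lower Bounds

### 5.1 Two-Party Reachability (Proof of Theorem 1.3)

We use the round-preserving lifting theorem of Chattopadhyay, Filmus, Koroth, Meir and Pitassi. We state it for the inner product function, whose discrepancy is at most $2^{-b/2}$.

**Fact 5.1 ([CFKMP21, Theorem 5.1]).** *There is a constant $c_0$ such that the following holds for all $\nu\ge2$ and $b\ge c_0\log\nu$. Let $\Pi$ be a public-coin protocol on inputs $A_1,\dots,A_\nu\in\{0,1\}^b$ and $B_1,\dots,B_\nu\in\{0,1\}^b$, with $R$ rounds and $C\le2b\nu$ bits. Then there is a randomized query algorithm with $R$ rounds and $O(C/b+1)$ queries such that, on every $z\in\{0,1\}^\nu$, its output is within statistical distance $1/100$ of the transcript of $\Pi$ on uniformly random inputs satisfying $\langle A_e,B_e\rangle\equiv z_e\pmod 2$ for all $e$.*

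**Theorem 5.2.** *Let $\ell,M\ge1$ and $x=r^\ell$. For some $b=\Theta(\log(Mx))$, there is a family of split layered graphs with $O(Mx^{d+3}b^{d+2})$ vertices and length at most $2bx$, on which every protocol with at most $x^\rho$ rounds communicates $\Omega(Mx^{2d-3})$ bits.*

*Proof.* Take $M$ valid level-$\ell$ instances. They have $\nu=M(K+K^2)^\ell$ leaves in total. Let $b=\lceil c_0\log\nu\rceil$.

Build the gates of these instances on disjoint copies of the box of points in Definition 3.3. Identify all entries into one vertex $s$, and all exits into one vertex $t$. By Theorem 3.6, this is a split layered graph in which $s$ reaches $t$ if and only if some instance is on.

Its length is $2b\cdot15^\ell\le2bx$. Each box has
$$(L_\ell+1)(2X_\ell+1)^d(H_\ell+1)(K^2+1)=O\big(b^{d+2}(15g)^{(d+2)\ell}\big)$$
points. Our choice of $r$ gives $(15g)^{d+2}=(360dr)^{d+2}=r^{d+3}$, so the number of vertices is as claimed.

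Suppose a protocol has at most $x^\rho$ rounds and $C$ bits. If $C>\nu$ we are done, since $\nu\ge Mx^{2d}$. Otherwise Fact 5.1 gives a query algorithm with at most $x^\rho$ rounds and $Q=O(C)$ queries that decides, with error at most $2/5$, whether one of $M$ valid instances is on.

Draw the $M$ instances independently from $\mu_\ell$, and choose one of them uniformly at random. All instances are off. Setting the key of the chosen one to $1$ changes the correct answer. So the algorithm must query this key with probability at least $1/5$.

The input is independent of the choice, so the chosen instance receives at most $Q/M$ queries in expectation in each round. By (1), $\theta\le8r^{-(2d-1)}\le r^{-(2d-2)}$. Theorem 3.2 now gives
$$\frac15\ \le\ x^{-(2d-2)}\cdot(x^\rho)^{1/\rho}\cdot\frac QM .$$
Hence $Q\ge Mx^{2d-3}/5$. ∎

*Proof of Theorem 1.3.* Choose $d\ge8$ with $(2d-3)/(d+4)\ge2-\eta$. Let $M=1$, and let $\ell$ be the largest integer with $x^{d+4}\le N$. For large $N$, the graphs of Theorem 5.2 have at most $N$ vertices, and we pad them with isolated vertices. Since $x=\Theta(N^{1/(d+4)})$, the theorem holds with $\delta=\rho/(d+5)$. ∎

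*Proof of Corollary 1.4.* An algorithm with $p$ passes and space $S$ gives a protocol with $2p$ rounds and $O(pS)$ bits. Apply Theorem 1.3 with $\eta/2$ in place of $\eta$. For distances, ignore the directions of the edges. The $s$-$t$ distance is $L$ if $s$ reaches $t$, and at least $L+2$ otherwise. ∎

### 5.2 From Networks to Protocols

**Lemma 5.3 (Simulation).** *Let $1\le D\le T$ and $n\ge16NT$. Suppose an algorithm solves $s$-$t$ reachability, or $(1+1/L)$-approximates undirected SSSP, in $T$ rounds on all $n$-node networks whose diameter lies in $[D,4D+2]$. Then reachability in $N$-vertex split layered graphs of length $L$ has a protocol with at most $5T/D$ rounds and $O((T^2/D)\log n)$ bits.*

*Proof.* **The network.** Let $\Lambda=2T+2$. Replace each vertex $a$ of the layered graph by a path $(a,0),\dots,(a,\Lambda)$. The nodes $(\cdot,m)$ form *column* $m$. An edge $aa'$ of Alice becomes a link between $(a,0)$ and $(a',0)$. An edge of Bob becomes the corresponding link in column $\Lambda$.

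Add a *hub*. For each column whose index is a multiple of $D$, add a *collector* adjacent to all nodes of that column. Join it to the hub by a *spoke*, which is a path with $D$ interior nodes. We count the collector and the interior of the spoke as part of the column.

There are at most $16NT$ nodes so far, and we reach exactly $n$ by attaching leaves to the hub. We call the links added after the columns *auxiliary*. Every node is within $2D+1$ hops of the hub, so the diameter lies in $[D,4D+2]$. The source is $(s,0)$ and the target is $(t,\Lambda)$.

**Reachability.** Keep the directions of the edges of the layered graph. Direct the path of $a$ toward column $\Lambda$ if $a$ lies in an odd layer, and toward column $0$ otherwise. Direct the auxiliary links away from the hub, and from collectors into their columns. The source then reaches the target if and only if $s$ reaches $t$.

**Distances.** Give weight $1$ to the links on the paths, weight $W=3n$ to the edges of the layered graph, and weight $(L+2)W$ to the auxiliary links. If $s$ reaches $t$, the distance is at most $LW+n$. Otherwise it is at least $(L+2)W$. Since $(1+1/L)(LW+n)<(L+2)W$, the approximation distinguishes the two cases.

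**The protocol.** The algorithm's random bits are public. Alice simulates columns $0,\dots,T+1$, and Bob simulates the others. Only columns $0$ and $\Lambda$ depend on the input. Apart from the hub's messages, information moves by at most one column per round. So for every $\tau\le T$, a player who knows the hub's messages up to round $\tau$ can compute everything that happens in his or her own columns up to round $\tau$.

The hub, its leaves and the spokes hold no input, and a message from a collector needs more than $D$ rounds to affect a message of the hub. Thus the messages that the collectors send into their spokes up to round $iD$ determine all messages of the hub up to round $(i+1)D$.

The players therefore proceed in phases of $D$ rounds. After each phase they exchange the messages that their collectors sent into the spokes during that phase. At the end, Bob announces the answer. This takes at most $2\lceil T/D\rceil+1\le5T/D$ messages. There are $O(T/D)$ collectors, and each contributes $O(T\log n)$ bits. ∎

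### 5.3 Putting Everything Together

*Proof of Theorem 1.1.* Since $\lambda<2/3$, we can choose $\eta>0$ with $(1-\lambda)(2-\eta)>\lambda$. Let $\delta_0$ be the constant that Theorem 1.3 gives for this $\eta$. Choose $\delta>0$ so small that
$$\delta<(1-\lambda-\delta)\,\delta_0\qquad\text{and}\qquad\lambda+2\delta<(1-\lambda-\delta)(2-\eta).$$
Set $D=\lceil n^\lambda\rceil$, $T=\lceil n^{\lambda+\delta}\rceil$ and $N=\lfloor n/(16T)\rfloor$.

By Lemma 5.3, a $T$-round algorithm gives a protocol with $O(n^\delta)=o(N^{\delta_0})$ rounds and $\tilde O(n^{\lambda+2\delta})=o(N^{2-\eta})$ bits. For large $n$, this contradicts Theorem 1.3. ∎

*Proof of Theorem 1.2(b).* Take $d=8$ and $c=\rho/2<1/20$. Let $x=r^\ell$ be the largest power of $r$ with $x\le\epsilon^{-1/2}$. Let $a$ be a sufficiently large constant. If $x\le\log^an$, the claim follows from the trivial $\Omega(D)$ bound. So assume $x>\log^an$.

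Set $D=\lceil\sqrt n\rceil$ and $T=\lfloor x^\rho D/5\rfloor$. Choose $M$ as large as possible such that the graphs of Theorem 5.2 have at most $n/(16T)$ vertices. Since $x\le n^{1/40}$, such an $M\ge1$ exists, and $M=\tilde\Omega(\sqrt n/x^{11+\rho})$. The length of these graphs is at most $2bx\le x^2\le1/\epsilon$.

By Lemma 5.3, a $T$-round $(1+\epsilon)$-approximation algorithm gives a protocol with at most $x^\rho$ rounds and $\tilde O(\sqrt n\,x^{2\rho})$ bits. Theorem 5.2 requires $\Omega(Mx^{13})=\tilde\Omega(\sqrt n\,x^{2-\rho})$ bits. The polylogarithmic factors here do not depend on $a$, so this is a contradiction when $a$ is large enough.

The algorithm therefore needs more than $T=\Omega(\sqrt n/\epsilon^{c})$ rounds. ∎

## 6 Open Problems

For $D\ge\sqrt n$, Theorem 1.1 identifies $n^{2/3}$ as the diameter from which exact SSSP is solvable in nearly $D$ rounds. For small diameters we have no such threshold.

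**Problem 6.1.** Does exact SSSP require $n^{1/2+\Omega(1)}$ rounds when $D=n^\lambda$, for every $\lambda\in(1/4,1/2)$?

Our bounds are polynomial, but their exponents are far from the upper bounds.

**Problem 6.2.** Determine the complexity of exact SSSP when $D=\Theta(\sqrt n)$. It lies between $n^{1/2+\delta}$ and $n^{3/5+o(1)}$.

**Problem 6.3.** Can SSSP be $(1+\epsilon)$-approximated in $\tilde O(\sqrt n+D/\epsilon)$ rounds? What is the best possible exponent of $1/\epsilon$?
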